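\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ctop}{c_{\mathrm{top}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
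\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[The quantum period and the dimension]{The quantum period of a Fano manifold, its asymptotics and the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the quantum period of a Fano manifold determines its dimension. This answers, for all smooth Fano varieties, a question of Coates, Kasprzyk and Veneziale. We first attach intersection numbers to the cycles in the jet spaces of the manifold, and we show that they are asymptotically nonnegative and solve a differential system of finite rank. Then we construct a flat pairing for this system from effective cycles. It follows that, in dimension $n$, the nonzero coefficients of the regularized quantum period have the exact order of magnitude $T^{d}d^{-n/2}$. In particular, only finitely many deformation families of Fano manifolds share a given quantum period.
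\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{quantum period} of a complex Fano manifold $X$ is the power series
$$G(t)=\sum_{d\geq 0}G_{d}t^{d}=\sum_{d\geq 0}c_{d}\frac{t^{d}}{d!}$$
whose coefficients are the genus zero, one-pointed descendant invariants of the class of a point, graded by the anticanonical degree. It is the basic invariant of the programme which aims at classifying Fano varieties by mirror symmetry \cite{CCGGK}, \cite{CCGK}. One would thus like to read the geometry of $X$ from $G$. The first question of this kind is the one raised in \cite{CKV}: does $G$ determine the dimension $n$ of $X$?

The answer suggested in \emph{loc.\ cit.} is that $n$ is visible in the growth of the coefficients, through a factor $d^{-n/2}$. This is proved there for weighted projective spaces and for toric varieties of Picard rank two, starting from closed formulas for $c_{d}$. When $X$ has a mirror Laurent polynomial with nonnegative coefficients, the same behaviour follows from the local limit theorem for random walks (see also \cite{LKH} for growth estimates obtained from a mirror). The corresponding asymptotics of $G(t)$ follow from Property $\cO$ and Gamma conjecture I, see \cite{GI}, but both can fail \cite{GHIKLS}.

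In this paper we make no assumption on the Fano manifold $X$. Let $r$ be the greatest common divisor of the integers $d$ such that $c_{d}\neq 0$. We prove (Theorem \ref{main}) that there are positive constants $T$, $C$, $C_{1}$, $C_{2}$ such that
$$C_{1}\frac{T^{d}}{d^{n/2}}\leq c_{d}\leq C_{2}\frac{T^{d}}{d^{n/2}}$$
for all large multiples $d$ of $r$, and such that $G(t)\sim Ct^{-n/2}e^{Tt}$ as $t\to+\infty$. We deduce (Corollary \ref{cor:dim}) that
\begin{enumerate}
\item the quantum period of a Fano manifold determines its dimension;
\item a power series is the quantum period of at most finitely many deformation families of Fano manifolds, all dimensions taken together.
\end{enumerate}

The exponent $n/2$ is easy to guess. The quantum connection has a flat pairing of weight $n$, and this fixes the exponent of any formal solution whose leading coefficient is not isotropic. The difficulty is to exclude isotropy, and this calls for positivity. Now $G_{d}$ is an enumerative number, but the invariants with one more insertion need not be: rational curves which are not free contribute to them, with unknown signs.

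We therefore work with the closure of the space of maps from $\PP^{1}$, and not with virtual classes of stable maps. We fix the image of $\infty$, and we ask the jet of the map at $0$ to lie in a given cycle. Such a condition is not transversal in general. It becomes so after a \emph{thickening} of the moduli space, in which the map is allowed a small polar part at $\infty$. The crucial observation is that the negativity created by this thickening is bounded, whereas the natural scale of the intersection numbers is the degree $d$. Effective cycles thus give asymptotically nonnegative numbers. A flat pairing then comes from the boundary of the space of curves with two fixed ends. It is an effective cycle which contains the diagonal, and this rules out isotropy.

Several ideas are borrowed. The picture of the quantum connection as a module of semi-infinite cycles, and the contraction of stable maps to polynomial maps, are due to Givental \cite{Gi1}, \cite{Gi2}. For flag varieties, Braverman \cite{Bra} expressed the $J$-function by volumes of spaces of based maps. The enumerative meaning of point descendants appears in \cite{To}; for recent applications of Gromov--Witten invariants to arbitrary Fano manifolds, see \cite{Op} and \cite{PD}. We make no claim of novelty for section \ref{sec:curves}. Our local models are a variant of those of Grinberg--Kazhdan \cite{GK} and Drinfeld \cite{Dr}.

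The paper is organized as follows. In section \ref{sec:curves} we interpret $G_{d}$ as a volume. The thickened moduli spaces are studied in section \ref{sec:thick}, and their intersection numbers in section \ref{sec:corr}. Section \ref{sec:pairing} is devoted to the pairing. The main theorem is stated and proved in section \ref{sec:asymp}.

\section{Quantum periods and rational curves}\label{sec:curves}

\subsection{The setting}\label{setting}

Let $X$ be a smooth complex Fano variety of dimension $n\geq 1$. The \emph{degree} of a curve is its anticanonical degree. We put $G_{0}=1$, $G_{1}=0$,
$$G_{d}=\sum_{\deg\beta=d}\langle[\mathrm{pt}]\,\psi^{d-2}\rangle_{0,1,\beta}\quad(d\geq 2),\qquad c_{d}=d!\,G_{d}.$$
The symbols $\lesssim$, $\asymp$ and $O(\cdot)$ refer to constants which do not depend on the degrees. Homology has rational coefficients.

We use two standard facts, see \cite[II.3, IV.3, V.2]{Ko}.
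\begin{itemize}
\item There is a point $x\in X$, fixed from now on, such that every rational curve through $x$ is free. A free curve has degree at least $2$, so the rational curves of degree $1$ sweep out a closed subset which does not contain $x$.
\item There is an integer $s_{0}$ such that any two distinct points of $X$ are joined by a very free curve of degree $s_{0}$. Finitely many degrees suffice by quasi-compactness, and multiple covers give a common one.
\end{itemize}
We embed $X$ in $\PP^{N}$ by $|-aK_{X}|$, with $x=[1:0:\cdots:0]$. We choose the affine coordinates $y=(y_{1},\dots,y_{N})$ so that $y'=(y_{1},\dots,y_{n})$ are local coordinates on $X$ at $x$. Degrees of curves in $\PP^{N}$ are divided by $a$.

On $\Mbar_{0,2}(\PP^{N},d)$, let $p_{1},p_{2}$ be the marked points, $L_{1},L_{2}$ the cotangent lines and $\psi_{i}=c_{1}(L_{i})$. The universal curve carries a meromorphic function $u$ with values in $L_{1}$, which has a simple pole of residue $1$ at $p_{1}$ and vanishes at $p_{2}$. Exchanging the two points we get a function $v$. The product $\tau=uv$ is constant on each curve. Locally it is a unit times $\prod_{\nu}\tau_{\nu}$, where $\nu$ runs over the nodes separating $p_{1}$ from $p_{2}$ and $\tau_{\nu}$ is the smoothing parameter of $\nu$.

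Let $d_{\nu}$ be the degree of the part of the curve lying on the same side of $\nu$ as $p_{2}$. We have the relation of Lee and Pandharipande \cite{LP}:
\begin{equation}\label{eq:LP}
L_{1}^{ad}\simeq\ev_{2}^{*}\cO(1)\otimes\ev_{1}^{*}\cO(-1)\otimes\cO\Big(\sum_{\nu}ad_{\nu}[\tau_{\nu}=0]\Big).
\end{equation}
It is obtained by taking the divisor of the product of the values of $u$ at the $ad$ points where the curve meets a hyperplane.

\subsection{The coefficients as volumes}

Let $M_{d}\subset\Mbar_{0,2}(X,d)$ be the locus of the stable maps $f$ such that $f(p_{1})=x$. The component containing $p_{1}$ is the \emph{core}. The connected components of the closure of its complement are the \emph{tails}. Each tail has positive degree, and $u$ is constant on it.

Let $A_{d}$ be the affine space of the tuples of polynomials $(P_{0},\dots,P_{N})$ in $u$, with $P_{0}$ monic of degree $ad$ and the other $P_{i}$ of smaller degree. We give the weight $j$ to the coefficients of $u^{ad-j}$. The contraction of \cite{Gi2} is a morphism
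$$\gamma:M_{d}\rightarrow\PP(A_{d})$$
to the corresponding weighted projective stack, and $\gamma^{*}\cO(1)=L_{1}$. It keeps the core, and it replaces a tail of degree $s$ over $u=u_{0}$ by the common factor $(u-u_{0})^{as}$.

For a pure-dimensional cone $Y\subset A_{d}$, we denote by $\vol Y$ the degree of the closure of $\PP(Y)$ with respect to $\cO(1)$. The maps $\PP^{1}\to X$ of degree $d$ which send $\infty$ to $x$ form a smooth cone $Z_{d}\subset A_{d}$ of pure dimension $d$.

\begin{lemma}\label{lem:dim}
(1) The locus of $M_{d}$ where the tails have total degree at least $s$ has an image of dimension at most $d-1-s/2$. The locus where the tail over $u=0$ has degree at least $s$ has an image of dimension at most $d-1-s$.\\
(2) We have $G_{d}=\vol Z_{d}$ for $d\geq 1$. In particular $G_{d}\geq 0$.
\end{lemma}

\begin{proof}
Cores of degree $d'$ depend on $d'$ parameters. A tail adds at most one parameter, its position. It adds none if it lies over $u=0$. It also adds none if it has degree $1$, because a core through $x$ meets the union of the rational curves of degree $1$ in a finite set. This gives (1).

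By the string equation, $G_{d}$ is the integral of $\psi_{1}^{d-1}$ on the virtual class of $M_{d}$. By (1) only the maps with smooth source contribute, and they are unobstructed. This gives (2).
\end{proof}

\begin{example}\label{ex:P1}
For $X=\PP^{1}$ we have $G_{2j}=1/j!^{2}$, and $G_{d}=0$ for $d$ odd. Thus $r=2$ and $c_{d}\asymp 2^{d}d^{-1/2}$ for $d$ even. We will use this example, with $a=1$, to check our formulas.
\end{example}

\subsection{Two gluing inequalities}

\begin{lemma}\label{lem:glue}
(1) If $G_{s}>0$ and $d>s$, then $G_{d}\geq(ad)^{-s}G_{d-s}$.\\
(2) For $x'\in X$ and $d>s_{0}$, the cone of the very free maps $f\in Z_{d}$ such that $f(0)=x'$ has volume at least $(ad)^{n-s_{0}}G_{d-s_{0}}$.
\end{lemma}

\begin{proof}
Put $s=s_{0}$ in case (2), and let $Y$ be the closure of the cone under consideration. Take a general map in any component of $Z_{d-s}$ and attach a tail of degree $s$ at $u=0$. In case (1) we take a free tail, and in case (2) a very free tail carrying $p_{2}$ with $f(p_{2})=x'$. The union can be smoothed keeping the constraints. Thus $Y$ contains $u^{as}Z_{d-s}$.

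By Lemma \ref{lem:dim}, a component of $Y$ of dimension greater than $d-s$ is not contained in the linear space $u^{as}A_{d-s}$. We cut it by a coordinate which vanishes on this linear space but not on the component. The dimension drops by one, the volume is multiplied by at most $ad$, and the union of the cones obtained still contains $u^{as}Z_{d-s}$. After $s$ steps (\emph{resp.} $s_{0}-n$ steps) the dimension is $d-s$, and the volume is at least $G_{d-s}$.
\end{proof}

\section{Thickened moduli spaces}\label{sec:thick}

\subsection{Construction}

We fix a large integer $m$. It will depend on finitely many cycles, which are themselves independent of $m$ and of the degrees.

\subsubsection{One end}
Near a point of $M_{d}$, trivialize $L_{1}$ in such a way that $\{|u|\geq 1\}$ is a disc in the core, without special point other than $p_{1}$, which is sent to a small coordinate ball around $x$. Consider the nearby pointed curves, equipped with a nearby holomorphic map $f:\{|u|<3\}\to X$ whose Laurent expansion on $1<|u|<3$ has the form
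$$y'\circ f=\sum_{j\leq m}h_{j}u^{j}.$$

These data form an analytic Deligne--Mumford stack. Indeed, let $h_{+}(u)$ be the strictly positive part of the expansion of $y\circ f$. Translations are automorphisms of $\PP^{N}$, and the translate of $f$ by $-h_{+}(u)$ extends to a stable map $f^{0}$ to $\PP^{N}$. Conversely, $f$ is recovered from $f^{0}$ and $h_{1},\dots,h_{m}$, because $y_{n+1},\dots,y_{N}$ are functions of $y'$ on $X$. The condition that $f$ takes its values in $X$ thus defines a closed analytic substack of an open set in a vector bundle over $\Mbar_{0,2}(\PP^{N},d)$.

The germ of this stack along $M_{d}$ does not depend on the trivializations. We denote it by $M_{d}^{\sharp}$. The coefficients $h=(h_{0},\dots,h_{m})$ define a section of
$$\cH=\bigoplus_{j=0}^{m}(L_{1}^{-j})^{\oplus n},$$
whose zero locus is $M_{d}$. Relation \eqref{eq:LP} holds on $M_{d}^{\sharp}$: we apply it to $f^{0}$, we have $f^{0}(p_{2})=f(p_{2})$, and $\ev_{1}^{*}\cO(1)$ is trivial.

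\subsubsection{Two ends}
Let $N_{d}\subset M_{d}$ be the locus where also $f(p_{2})=x$. We allow polar parts at both marked points, using $u$ and $v$. We get in the same way a germ $N_{d}^{\sharp}$ along $N_{d}$, with a section $h$ of a bundle $\cH$ of rank $2n(m+1)$.

At a point where $\tau=0$ there are two cores. The part of the curve between them, which may be just a node, is called the \emph{bridge}. We count it among the tails, as the tail over the origin $u=v=0$.

\subsubsection{Bounded points}
Put $\kappa=2n+2$. A point of $M_{d}$, of $M_{d_{1}}\times M_{d_{2}}$ or of $N_{d}\cap\{\tau=0\}$ is \emph{bounded} if the total degree of its tails is at most $\kappa$.

We denote by $J_{\ell}$ the variety of $\ell$-jets of maps $(\C,0)\to X$, on which $\C^{*}$ acts by rescaling the variable. On the locus of smooth curves in $M_{d}^{\sharp}$, the jet of $f$ at $u=0$ gives a map $\jmath$ to $[J_{\ell}/\C^{*}]$.

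At any point of $M_{d}^{\sharp}$ or $N_{d}^{\sharp}$, the frame $\partial/\partial y'$ extends $f^{*}T_{X}$ to a vector bundle $V$ on the whole curve.

\begin{lemma}\label{lem:vanish}
There is a constant $c$, independent of $d$ and $m$, such that near any bounded point the summands of $V$ on the cores have degree at least $-c$. If $m\geq\ell+c$, then near such a point the locus of smooth curves is smooth. Its dimension is $d-1+\rk\cH$ in $M_{d}^{\sharp}$ and $d-n-1+\rk\cH$ in $N_{d}^{\sharp}$. In the first case $\jmath$ is smooth.
\end{lemma}

\begin{proof}
At a bounded point $V$ is nef on the cores, and the tails vary in a bounded family. Hence $h^{1}(V)$ is bounded independently of $d$. The same bound holds nearby by semicontinuity. It holds on each core, because restriction is surjective on $H^{1}$. This gives $c$. On a fixed smooth curve, deformations and obstructions are given by $H^{0}$ and $H^{1}$ of $V(mp_{1})$, \emph{resp.} of $V(mp_{1}+mp_{2})$. The other assertions follow.
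\end{proof}

\subsection{Local structure}

Let $B$ be the $u$-line (one end) or the curve $uv=\tau$ (two ends). The natural map $\pi$ to $B$ contracts the tails. The \emph{germ} $\mathfrak{g}$ at a point $o\in B$ is the formal neighbourhood of $\Gamma=\pi^{-1}(o)$, together with $\pi$, $f$, and the point $p_{2}$ if it lies on $\Gamma$. It consists of $\Gamma$, which is a tail or a point, and of one or two branches. Its \emph{$\ell$-jet} is the map $f|_{\Gamma}$ together with the $\ell$-jets of $f$ on the branches.

We will compare the thickened spaces with algebraic ones. A \emph{model point} is a point of some $\Mbar_{0,2}(X,d')$ which has no tail except over the origin, and such that $f^{*}T_{X}$ is sufficiently ample on the core (\emph{resp.} on the two cores).

Every $\ell$-jet of a germ at the origin occurs at a model point. Indeed, compose a very free curve through a given point with a high power of $u$. The jet at $0$ is then constant, and the jet map is smooth. Its image is open and invariant under $\C^{*}$, so it contains all the jets at the given point. For tails of degree at most $\kappa$, finitely many degrees $d'$ suffice by quasi-compactness.

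In the next statement we work in charts of the stacks, and we add trivializations of the $L_{i}$ to the data.

\begin{proposition}\label{prop:local}
For every $\ell$ there are integers $\ell'$ and $m_{0}$ with the following properties.\\
(1) To each germ $\mathfrak{g}$ at the origin, of degree at most $\kappa$, is attached a complete Noetherian local algebra $R(\mathfrak{g})$. It carries smoothing parameters for the nodes of $\mathfrak{g}$ and, in the case of one end, the $\ell$-jets of $u$ and $f$ at $p_{2}$. Up to isomorphism, these data depend only on the $\ell'$-jet of $\mathfrak{g}$.\\
(2) Let $m\geq m_{0}$. Let $\xi$ be a model point, or a point of $M_{d}^{\sharp}$ or $N_{d}^{\sharp}\cap\{\tau=0\}$ near a bounded point, and let $\mathfrak{g}$ be its germ at the origin. The completed local ring at $\xi$ is a power series ring over $R(\mathfrak{g})\widehat{\otimes}R'$, compatibly with the data in (1). The algebra $R'$ contains the smoothing parameters of the other nodes, and $R'=\C$ if there are none.
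\end{proposition}

\begin{proof}
\emph{A group action.} Consider the germ at any point $o$. Put $w=u-u(o)$ and $\mathfrak{b}=(w^{\ell+1})$ if $o$ is a smooth point on the $u$-axis, and similarly on the $v$-axis. Put $w=u+v$ and $\mathfrak{b}=(u,v)$ at the node. Choose a linear form $\lambda$ on $\PP^{N}$ which vanishes neither on a component of $\Gamma$ nor at a special point. It is a function on the total space $\widetilde{X}$ of $\cO_{X}(-1)$.

Take a deformation of the germ over an Artin local algebra $A$. The zero scheme of $\lambda\circ f$ is finite and flat over $A$. Let $Q$ be the characteristic polynomial of $w$ on it. By the Cayley--Hamilton theorem, $f$ has a unique lift $\tilde{f}$ to $\widetilde{X}$ such that $\lambda\circ\tilde{f}=Q(w)$.

Consider the vector fields on $\widetilde{X}$ which kill $\lambda$, with coefficients in $\mathfrak{m}_{A}\mathfrak{b}$, completed $w$-adically. Their exponentials form a smooth group functor $\mathcal{G}$, which acts on the lifts $\tilde{f}$. The flows preserve $\lambda$, hence both the zero section and the inverse image of the hyperplane. They do not change $Q$, so $\mathcal{G}$ acts on the deformations of the germ. It changes neither the curve nor the $\ell$-jets at $p_{2}$.

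\emph{Finiteness.} Choose $b$ such that $T_{X}(b)$ is globally generated. A section of this bundle gives a vector field on $\{\lambda\neq 0\}\subset X$. Its lift which kills $\lambda$ becomes regular on $\widetilde{X}$ after multiplication by $\lambda^{b+1}$. On the germ itself we have $Q=w^{j}$ with $j\leq a\kappa$. Put $\ell'=\ell+1+(b+1)a\kappa$. We get:

\smallskip\noindent
$(*)$ every section of $f^{*}T_{X}$ which vanishes on $\Gamma$, and to order $\ell'$ on the branches, is induced by such vector fields with coefficients in $\mathfrak{b}$.
\smallskip

Deformations modulo $\mathcal{G}$ thus have a finite-dimensional tangent space, and they have a hull by \cite{Sc}. This hull is $R(\mathfrak{g})$.

Suppose that two germs have the same $\ell'$-jet. By $(*)$, the lowest term of their difference on a branch can be removed by a flow with coefficients in $\mathfrak{b}$. The orders of these coefficients increase at each step, so the successive flows converge. Their product sends one germ to the other and normalizes $\mathcal{G}$. This proves (1).

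\emph{Versality.} Consider the germs of $\xi$ at the origin and at the positions of the other tails. There are at most $\kappa+1$ such points $o_{j}$. It is enough to show that the deformations of $\xi$ are formally smooth over the product of the local functors modulo the groups $\mathcal{G}$.

Take a small extension, a global deformation, and lifts of its germs. The map $\pi$ is an isomorphism away from the $o_{j}$, so the lifted local curves glue to a global one. Away from the $o_{j}$ the map $f$ lifts locally. By $(*)$ we are free to change the given lifts to order $\ell'$ on the branches; in particular we may take them convergent. The obstruction to gluing therefore lies in $H^{1}$, on the cores, of $V(mp_{i}-\ell'\sum_{j}o_{j})$. This group vanishes for $m\geq(\kappa+1)\ell'+c$, by Lemma \ref{lem:vanish}. At a model point the obstruction lies in $H^{1}$ of $f^{*}T_{X}(-\ell'o)$, which vanishes too.
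\end{proof}

\subsection{Jet cycles and their boundary}

Let $q\in\{1,2\}$. For $\bd=(d_{1},\dots,d_{q})$ we put $M_{\bd}=\prod_{j}M_{d_{j}}$ and $M_{\bd}^{\sharp}=\prod_{j}M_{d_{j}}^{\sharp}$. The bundle $\cH$ is now the sum of the bundles of the factors.

\begin{definition}
A \emph{jet cycle} is a rational linear combination of $(\C^{*})^{q}$-invariant subvarieties of some $J_{\ell}^{q}$, of a given codimension $e\leq n+1$. We identify it with its inverse images in the higher jet spaces. If $\cD$ is irreducible, $\overline{\cD}_{\bd}$ is the sum of those components of the closure of $\jmath^{-1}(\cD)$ in $M_{\bd}^{\sharp}$ which contain a bounded point. We extend this definition by linearity.
\end{definition}

By Lemma \ref{lem:vanish}, $\overline{\cD}_{\bd}$ has dimension $\sum_{j}(d_{j}-1)+\rk\cH-e$. In the same way, the locus of smooth curves in $N_{d}^{\sharp}$ gives a cycle $\mathcal{N}_{d}$ of dimension $d-n-1+\rk\cH$.

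Let $Y$ be $\overline{\cD}_{\bd}$, with $\cD$ irreducible, or $\mathcal{N}_{d}$. We consider expressions
$$\varphi=\jmath^{*}g\cdot\prod_{\nu}\tau_{\nu}^{\epsilon_{\nu}}.$$
Here $g$ is a nonzero homogeneous rational section on $\cD$ of a line bundle coming from $X^{q}$, and $g=1$ if $Y=\mathcal{N}_{d}$. The exponent $\epsilon_{\nu}$ is a fixed function of the degrees of the two parts into which $\nu$ cuts the tail over the origin.

Let $\partial_{\bs}Y$ be the sum of the cycles $\ord_{E}(\varphi)E$, where $E$ runs over the boundary divisors of $Y$ whose general point has tails of degrees $\bs$ over the origin. For $Y=\overline{\cD}_{\bd}$ we take $\bs\neq 0$. For $Y=\mathcal{N}_{d}$ we take the divisors contained in $\{\tau=0\}$, and $\bs\geq 0$ is the degree of the bridge. Forgetting these tails gives a proper map $F$ to $M^{\sharp}_{\bd-\bs}$, \emph{resp.} to the union of the $M^{\sharp}_{(d_{1},d_{2})}$ with $d_{1}+d_{2}+\bs=d$. It is compatible with $h$.

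\begin{lemma}\label{lem:boundary}
Near the bounded points, $\varphi$ has no zero and no pole along a divisor whose general point has a tail away from the origin. For $|\bs|\leq n+1$ there is an invariant cycle $\cD_{\bs}$ in a jet space, independent of the degrees and of $m\gg 0$, such that $F_{*}\partial_{\bs}Y=\overline{\cD_{\bs}}$ near the points whose tails have total degree at most $\kappa-|\bs|$. It is effective if $\varphi$ is regular.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:local}, the completion of $Y$ is the product of three factors. The first one is the closure, in $\operatorname{Spec}R(\mathfrak{g})$, of the locus where all the nodes are smoothed and the jet lies in $\cD$ (for $q=2$ we use the two germs at the origin). The second one is the closure, in $\operatorname{Spec}R'$, of the locus where all the nodes are smoothed. The third one is smooth. Up to a unit, $\varphi$ is a function on the first factor. This gives the first assertion.

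We may thus work on the stratum where there is no tail away from the origin. Let $\mathcal{T}$ be the stack of the $\ell'$-jets of germs of degree $\bs$. It is a fibre product, over $X$, of jet spaces and of spaces of stable maps, and it is proper over the jet spaces. The stratum is smooth over $\mathcal{T}$, by Lemma \ref{lem:vanish}.

By Proposition \ref{prop:local}, the multiplicity of the positive part of $\partial_{\bs}Y$ at a point of the stratum depends only on its image in $\mathcal{T}$. The same function on $\mathcal{T}$ gives this multiplicity at the model points. These form an algebraic stack which is smooth and surjective over $\mathcal{T}$. The support therefore descends to a closed subset of $\mathcal{T}$, and the positive part is everywhere the inverse image of one algebraic cycle on $\mathcal{T}$. The same holds for the negative part. We define $\cD_{\bs}$ as the direct image of the difference.
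\end{proof}

\section{Correlators}\label{sec:corr}

All the degrees are large in this section.

\subsection{Definition and relations}

Let $\psi_{(j)}$ be the class $\psi_{1}$ of the $j$-th factor of $M_{\bd}$. For a class $\xi\in H_{*}(M_{\bd})$ of complex dimension $\sum_{j}(d_{j}-1)-e$, we put
$$I(\xi)=\sum_{|\bi|=e,\ \bi\geq 0}z^{\bi}\int_{\xi}\prod_{j}\psi_{(j)}^{d_{j}-1-i_{j}}\in\Q[z_{1},\dots,z_{q}].$$
By Lemma \ref{lem:dim} we have $\psi_{(j)}^{d_{j}}=0$, so that $I(\psi_{(j)}\xi)=z_{j}I(\xi)$. By the same lemma,
\begin{equation}\label{eq:negl}
I(\xi)=0\ \text{ if $\xi$ is supported where the tails have total degree }>2e.
\end{equation}

For an analytic cycle $Y$ on a thickened space, let $Y^{\vir}$ be its cap product with the inverse image by $h$ of the Thom class of $\cH$. It is a homology class on the compact locus $\{h=0\}$. This construction commutes with proper direct images and with cap products.

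\begin{definition}
The \emph{correlator} of a jet cycle $\cD$ of codimension $e$ is the homogeneous polynomial $\langle\cD\rangle_{\bd}=I(\overline{\cD}_{\bd}^{\,\vir})$, of degree $e$.
\end{definition}

\begin{proposition}\label{prop:relation}
Let $\cD$ be irreducible, of codimension $e\leq n$. Let $g$ be a nonzero rational section on $\cD$ of $\cO(b,\dots,b)$, homogeneous of weight $(\chi_{1},\dots,\chi_{q})$. There are finitely many jet cycles $\cD_{\bs}$, of codimension $e+1-|\bs|$, such that
$$\Big(\sum_{j}(abd_{j}-\chi_{j})z_{j}\Big)\langle\cD\rangle_{\bd}=\langle\dv g\rangle_{\bd}+\sum_{\bs\neq 0}z^{\bs}\langle\cD_{\bs}\rangle_{\bd-\bs}.$$
\end{proposition}

\begin{proof}
By \eqref{eq:LP}, the expression
\begin{equation}\label{eq:sigma}
\sigma=\jmath^{*}g\cdot\prod_{\nu}\tau_{\nu}^{abd_{\nu}}
\end{equation}
is a meromorphic section, on $\overline{\cD}_{\bd}$, of a line bundle with first Chern class $\sum_{j}(abd_{j}-\chi_{j})\psi_{(j)}$. Its divisor is computed by the smoothness of $\jmath$ on the locus of smooth curves, and by Lemma \ref{lem:boundary} on the boundary. Divisors with $|\bs|>e+1$ are contracted by $F$. The components which these statements do not cover contribute zero, by \eqref{eq:negl}.
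\end{proof}

\begin{example}
For $X=\PP^{1}$, the derivative $f'(0)$ is a section of $\cO(1)$ of weight $1$, and there is no boundary term. We get $\langle\{f'(0)=0\}\rangle_{d}=(d-1)zG_{d}$. Indeed, the value at $0$ of the Wronskian has weight $d-1$.
\end{example}

\subsection{Positivity}

\begin{lemma}\label{lem:rees}
Let $Y$ be a reduced excellent scheme of characteristic zero, $\mathfrak{a}$ an ideal and $\sigma$ a function on $Y$. Assume that $Y$ has a resolution on which $\sigma$ vanishes to order at most $C$ at every point. Then $\ord_{E}\sigma\leq C\ord_{E}\mathfrak{a}$ for every component $E$ of the exceptional divisor of the normalized blow-up of $\mathfrak{a}$.
\end{lemma}

\begin{proof}
The valuation $\ord_{E}$ still comes from the normalized blow-up of $\mathfrak{a}$ on the resolution, and on the completed local ring $K[\![x_{1},\dots,x_{j}]\!]$ at its centre. For $\phi\in\mathfrak{a}$, the derivation $\phi\,\partial/\partial x_{i}$ preserves $\mathfrak{a}$. It thus acts on the extended Rees algebra, and on its normalization by \cite{Se}. It kills the equation of the special fibre, hence preserves each component of this fibre. It follows that $\partial/\partial x_{i}$ lowers $\ord_{E}$ by at most $\ord_{E}\mathfrak{a}$. At most $C$ such derivations turn $\sigma$ into a unit.
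\end{proof}

\begin{proposition}\label{prop:positive}
Let $\cD$ be an effective jet cycle. Put $U=\bd^{\bi}\prod_{j}G_{d_{j}}$. The coefficient of $z^{\bi}$ in $\langle\cD\rangle_{\bd}$ is the sum of a nonnegative number, which is $O(U)$, and of an error $O(U\sum_{j}1/d_{j})$. Moreover $\langle X\rangle_{d}=G_{d}$.
\end{proposition}

\begin{proof}
\emph{A polynomial with nonnegative coefficients.} We may assume that $\cD$ is irreducible, of codimension $e$. Let $Y'$ be the normalized blow-up of $Y=\overline{\cD}_{\bd}$ along $h=0$, and let $E=\sum m_{\alpha}E_{\alpha}$ be its exceptional divisor. The section $h$ makes $\cO(E)$ a subbundle of $\cH$, with quotient $\cQ$. The class $Y^{\vir}$ is the direct image of $\ctop(\cQ)\cap[E]$; in particular it is algebraic. We twist by a formal line bundle with first Chern class $\eta$ and we put
$$\Phi_{\alpha}=I\big(\ctop(\cQ\otimes\eta)\cap[E_{\alpha}]\big),\qquad\Phi(Y)=\sum_{\alpha}m_{\alpha}\Phi_{\alpha}.$$
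These are homogeneous polynomials of degree $e$ in $z$ and $\eta$, and $\Phi(Y)=\langle\cD\rangle_{\bd}$ for $\eta=0$. By the projection formula, $\Phi(Y)$ can be computed on any modification of $Y$ on which $h$ defines a Cartier divisor.

Write $\eta=\eta'+m\sum_{j}z_{j}$. The twist of $\cH$ by $m\sum_{j}\psi_{(j)}$ is a sum of semi-ample line bundles on $M_{\bd}$, so the corresponding twist of $\cQ$ is nef on $E_{\alpha}$. The Chern classes of a nef bundle have nonnegative degree on subvarieties \cite[8.2]{La}; we apply this on a finite cover of $E_{\alpha}$ by a projective variety. Hence $\Phi_{\alpha}$ has nonnegative coefficients as a polynomial in $z$ and $\eta'$.

\emph{An upper bound.} We claim that, coefficient by coefficient,
\begin{equation}\label{eq:bezout}
\Phi(\overline{\cD}_{\bd})\lesssim\Big(\eta'+\sum_{j}d_{j}z_{j}\Big)^{e}\prod_{j}G_{d_{j}}.
\end{equation}
For $e=0$, only the smooth curves contribute, by \eqref{eq:negl}, and $h$ is transversal along them. Thus $\Phi=\prod_{j}G_{d_{j}}$, by Lemma \ref{lem:dim}.

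An irreducible jet cycle $\cD'$ of codimension $e+1$ is a component of $\dv g$ on some irreducible $\cD$ of codimension $e$, with $g$ regular and $b\geq\chi_{j}$ for all $j$. The pole of $\jmath^{*}g$ along $\tau_{\nu}=0$ has order at most $\chi_{j}$, so the section $\sigma$ of \eqref{eq:sigma} is regular. On $Y'$ we write
$$\dv\sigma=D'+\sum_{\alpha}r_{\alpha}E_{\alpha},$$
where $D'$ is effective and has no component in $E$. Put $\zeta=c_{1}(\cO(-E))$ and $l(z)=\sum_{j}(abd_{j}-\chi_{j})z_{j}$. Then
$$D'\cdot E=l(\psi)\cap[E]+\sum_{\alpha}r_{\alpha}\,\zeta\cap[E_{\alpha}].$$
Now $(\eta-\zeta)\ctop(\cQ\otimes\eta)=\ctop(\cH\otimes\eta)$ is a polynomial in $\eta$ and the $\psi_{(j)}$. Also $I([E_{\alpha}])=0$, because $\rk\cH>e+1$. We may therefore replace $\zeta$ by $\eta$, and we get
$$\Phi(D')=l(z)\Phi(Y)+\eta\sum_{\alpha}r_{\alpha}\Phi_{\alpha}.$$

If $\Phi_{\alpha}\neq 0$, the image of $E_{\alpha}$ contains a bounded point. At this point $Y$ is a product as in the proof of Lemma \ref{lem:boundary}, and $\sigma$ comes from the first factor. Up to smooth factors, this first factor is a completion of one of finitely many algebraic stacks, given by the model points. Resolve these stacks once and for all, and let $C$ bound the order of $\sigma$ on the resolutions. Taking the product with any resolution of the second factor, we can apply Lemma \ref{lem:rees}. Thus $r_{\alpha}\leq Cm_{\alpha}$, with $C$ independent of $\bd$.

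The direct image of $D'$ contains $\overline{\cD'}_{\bd}$, and the other components of $D'$ contribute nonnegatively. Hence
$$\Phi(\overline{\cD'}_{\bd})\leq\Phi(D')\leq(l(z)+C\eta)\,\Phi(Y),$$
and \eqref{eq:bezout} follows by induction.

\emph{Conclusion.} We obtain the correlator by putting $\eta'=-m\sum_{j}z_{j}$. The terms of $\Phi$ without $\eta'$ give the nonnegative number. By \eqref{eq:bezout}, the other terms give the error.
\end{proof}

\begin{corollary}\label{cor:ratio}
We have $c_{d+r}\asymp c_{d}$ and $c_{d}>0$ for the large multiples $d$ of $r$.
\end{corollary}

\begin{proof}
Let $X_{e}\subset X$ be the intersection of $e$ general hyperplanes, so that $X_{n+1}$ is empty. We put $z=1$. Propositions \ref{prop:relation} and \ref{prop:positive} give
$$ad\,\langle X_{e}\rangle_{d}=\langle X_{e+1}\rangle_{d}+\sum_{s=1}^{e+1}O(d^{e+1-s}G_{d-s}).$$
Combining these relations for $e=0,\dots,n$, we get $c_{d}\lesssim\max_{1\leq s\leq n+1}c_{d-s}$. By iteration, $c_{d}\lesssim\max_{L\leq s\leq L+n}c_{d-s}$ for any fixed $L\geq 1$.

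On the other hand, by Lemma \ref{lem:glue}, the $s$ such that $G_{s}>0$ form a semigroup, and $c_{d}\gtrsim c_{d-s}$ for each of them. This semigroup contains $s_{0}$ and all the large multiples of $r$. If $L$ is large, both $c_{d}$ and $c_{d+r}$ are therefore comparable with $\max_{L\leq s\leq L+n}c_{d-s}$.
\end{proof}

From now on we put $\tilde{c}(k)=c_{r\lceil k/r\rceil}$, so that $\tilde{c}(k+1)\asymp\tilde{c}(k)$.

\subsection{Finiteness}

It is convenient to index the correlators by the powers of the classes $\psi$. For $\cD$ of codimension $e$ and $|\bi|=e$, we put
$$\cD^{\bi}(\bk)=\int_{\overline{\cD}_{\bd}^{\,\vir}}\prod_{j}\psi_{(j)}^{k_{j}},\qquad d_{j}=k_{j}+1+i_{j}.$$
We omit $\bi$ if $q=1$. Recall that a sequence is \emph{holonomic} if its generating series solves a linear differential equation with polynomial coefficients. Holonomic sequences are stable under sums, shifts and termwise products.

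\begin{proposition}\label{prop:finite}
Let $\cD$ be a jet cycle of codimension at most $n$.\\
(1) If $q=1$, the sequence $(k+1)!\,\cD(k)$ is holonomic and is $O(\tilde{c}(k))$.\\
(2) If $q=2$, then $(k_{1}+1)!\,(k_{2}+1)!\,\cD^{\bi}(k_{1},k_{2})$ is, for large $k_{1}$ and $k_{2}$, a finite sum of products $\phi(k_{1})\phi'(k_{2})$ of holonomic sequences which are $O(\tilde{c})$.
\end{proposition}

\begin{proof}
Let $Y$ be the cycle on $M_{\bd}^{\sharp}$ attached to the whole of $X^{q}$. Call a cycle $S$ on $X^{q}$ \emph{general} if, near the bounded points, its inverse image by $\ev_{2}$ has the expected codimension in the boundary of $Y$. By Proposition \ref{prop:local} this can be tested at the model points. It thus holds as soon as $S$ meets properly finitely many subvarieties of $X^{q}$. By Chow's moving lemma, every cycle is rationally equivalent to a general one.

If $S$ is general, $\ev_{2}^{*}[S]\cap[Y]$ and $\overline{S}_{\bd}$ differ by a class supported away from the bounded points. Let $\xi_{i}(k)\in H_{2i}(X)$ be the algebraic class $\ev_{2*}(\psi_{1}^{k}\cap\overline{X}^{\,\vir}_{k+1+i})$. We get
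$$S^{\bi}(\bk)=[S]\cdot\big(\xi_{i_{1}}(k_{1})\times\cdots\times\xi_{i_{q}}(k_{q})\big).$$
This is multilinear in the \emph{numerical} classes of the $\xi_{i}(k)$, because $S$ is an algebraic correspondence. Choose general cycles $S_{1},\dots,S_{\rho}$, of codimensions $e_{1},\dots,e_{\rho}$, which form a basis of the cycles on $X$ modulo numerical equivalence. Then $S^{\bi}(\bk)$ is a linear combination of products of the sequences $S_{l}(k_{j})$.

By \cite[2.1]{Br}, the equivariant Chow group of $J_{\ell}^{q}$ is generated over $\Q[z]$ by the invariant subvarieties. The relations are those of Proposition \ref{prop:relation} with $b=0$, without the boundary terms. By homotopy invariance this group is $A_{*}(X^{q})_{\Q}[z]$. The boundary terms have smaller codimension than $\dv g$. By induction on the codimension, any $\cD^{\bi}(\bk)$ is thus a linear combination, with constant coefficients, of products of shifts $S_{l}(k_{j}+i)$, $i\geq 0$.

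Finally we apply Proposition \ref{prop:relation} to $S_{l}$ and to a linear form $g$. It expresses $(k+2+e_{l})S_{l}(k+1)$ as a linear combination of the same shifts, with constant coefficients. Up to Laurent polynomials, this is a first order differential system for the series $\sum_{k}S_{l}(k)t^{k}$. The sequences $S_{l}$ are therefore holonomic. The bounds follow from Proposition \ref{prop:positive} and Corollary \ref{cor:ratio}.
\end{proof}

\section{The pairing}\label{sec:pairing}

\subsection{An effective diagonal}

We apply Lemma \ref{lem:boundary} to $\mathcal{N}_{d}$, for bridges of degree $s=0,\dots,n$. The choice $\epsilon_{\nu}=1$ gives a cycle $\delta_{s}$. For $j=1,2$, taking for $\epsilon_{\nu}$ the degree of the part of the bridge on the side of $p_{j}$ gives a cycle $\delta_{s,j}$. These are effective jet cycles of codimension $n-s$, with $q=2$, and
$$\delta_{s,1}+\delta_{s,2}=s\,\delta_{s}.$$
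When the bridge is a node, the map is unobstructed and $\tau$ is a local coordinate. Thus $\delta_{0}$ is the diagonal of $X\times X$.

For large $k_{1}$ and $k_{2}$ we put
\begin{align*}
D(\bk)&=(k_{1}+1)!\,(k_{2}+1)!\sum_{s+|\bi|=n}\delta_{s}^{\bi}(\bk),\\
D_{j}(\bk)&=(k_{1}+1)!\,(k_{2}+1)!\sum_{s+|\bi|=n}\big(i_{j}\,\delta_{s}^{\bi}(\bk)+\delta_{s,j}^{\bi}(\bk)\big).
\end{align*}
The dimension of $X$ enters through the identity
\begin{equation}\label{eq:weight}
D_{1}+D_{2}=nD.
\end{equation}

\begin{proposition}\label{prop:size}
Put $U=\tilde{c}(k_{1})\tilde{c}(k_{2})$. The sequences $D$, $D_{1}$ and $D_{2}$ are $O(U)$. The negative part of $D$ is $O(U/k_{1}+U/k_{2})$. If $k_{1}+1+n$ and $k_{2}+1$ are large multiples of $r$, then $D\gtrsim U$.
\end{proposition}

\begin{proof}
The first two assertions follow from Proposition \ref{prop:positive}. For the last one, put $d_{1}=k_{1}+1+n$ and $d_{2}=k_{2}+1$. All the cycles are effective, so it is enough to bound from below the coefficient of $z_{1}^{n}$ in one of the polynomials $\Phi_{\alpha}$ attached to $\delta_{0}$.

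Consider the pairs $(f_{1},f_{2})\in Z_{d_{1}}\times Z_{d_{2}}$ such that $f_{1}$ is very free and $f_{1}(0)=f_{2}(0)$. Along this locus $h$ is transversal. The corresponding components $E_{\alpha}$ thus contribute the multidegree of its closure. We compute the coefficient of $z_{1}^{n}$ by projecting to $Z_{d_{2}}$. By Lemma \ref{lem:glue} it is at least
$$(ad_{1})^{n-s_{0}}G_{d_{1}-s_{0}}G_{d_{2}}.$$
By Corollary \ref{cor:ratio} this is $\gtrsim d_{1}^{n}G_{d_{1}}G_{d_{2}}$, which gives the claim.
\end{proof}

\subsection{Flatness}

For $d=k_{1}+k_{2}+n+1$, define
$$W(k_{1},k_{2})=d\cdot k_{1}!\,k_{2}!\int_{\mathcal{N}_{d}^{\vir}}\psi_{1}^{k_{1}}\psi_{2}^{k_{2}}.$$

\begin{proposition}\label{prop:flat}
For large $k_{1}$ and $k_{2}$ we have
$$W(k_{1}+1,k_{2})=D(\bk)+\frac{D_{2}(\bk)}{k_{2}+1},\qquad W(k_{1},k_{2}+1)=D(\bk)+\frac{D_{1}(\bk)}{k_{1}+1}.$$
\end{proposition}

\begin{proof}
Let $d=k_{1}+k_{2}+n+2$. Both evaluation bundles in \eqref{eq:LP} are trivial on $N_{d}^{\sharp}$, so that $d\psi_{1}=\sum_{\nu}d_{\nu}[\tau_{\nu}=0]$. We intersect this relation with $\mathcal{N}_{d}$ and with $\psi_{1}^{k_{1}}\psi_{2}^{k_{2}}$.

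We count dimensions as in Lemma \ref{lem:dim}, for the two cores. The monomial $\psi_{1}^{k_{1}}\psi_{2}^{k_{2}}$ vanishes on the locus where the bridge has degree $s$ and the other tails have total degree greater than $2(n-s)$. Lemma \ref{lem:boundary} therefore computes all the contributions.

If the two sides of the bridge have degrees $d_{1}$ and $d_{2}$, then $d_{\nu}$ is the sum of $d_{2}$ and of the degree of the part of the bridge on the side of $p_{2}$. We get
$$d\int_{\mathcal{N}_{d}^{\vir}}\psi_{1}^{k_{1}+1}\psi_{2}^{k_{2}}=\sum_{s+|\bi|=n}\big((k_{2}+1+i_{2})\,\delta_{s}^{\bi}(\bk)+\delta_{s,2}^{\bi}(\bk)\big).$$
This is the first formula. The second one is symmetric.
\end{proof}

\begin{example}
For $X=\PP^{1}$ only $\delta_{0}$ contributes. We find
$$\int_{\mathcal{N}_{d}^{\vir}}\psi_{1}^{2j_{1}-1}\psi_{2}^{2j_{2}-1}=\frac{j_{1}j_{2}}{(j_{1}+j_{2})\,j_{1}!^{2}\,j_{2}!^{2}},$$
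the usual two-point descendant invariant of $\PP^{1}$.
\end{example}

\begin{remark}
Proposition \ref{prop:flat} and \eqref{eq:weight} play the role of the flatness and of the weight of the Poincar\'e pairing in quantum cohomology. We do not identify our correlators with Gromov--Witten invariants, except for $\langle X\rangle_{d}=G_{d}$, and no such identification is needed. $\blacklozenge$
\end{remark}

\section{Asymptotics}\label{sec:asymp}

\subsection{The exponential rate}

\begin{lemma}\label{lem:doubling}
There is $T>0$ such that the sequence $\alpha(k)=T^{-k}\tilde{c}(k)$ satisfies $\alpha(k+j)\asymp\alpha(k)$, uniformly for $k$ large and $0\leq j\leq k$.
\end{lemma}

\begin{proof}
Consider a line $k_{1}+k_{2}=\mathrm{const}$ on which $r$ divides $k_{1}+k_{2}+n+1$. By Propositions \ref{prop:size} and \ref{prop:flat}, two consecutive values of $W$ on it differ by $O(U/k_{1}+U/k_{2})$, and one value out of $r$ is $\asymp U$. Hence $W\asymp U$ on this line when $k_{1}$ and $k_{2}$ are large, and the increments of $\log W$ are $O(1/k_{1}+1/k_{2})$.

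Put $\phi=\log\tilde{c}$. Moving from $(k,l+j)$ to $(k+j,l)$, we get
$$\big|\phi(k+j)-\phi(k)-\phi(l+j)+\phi(l)\big|\leq C\qquad(0\leq j\leq k\leq l).$$
The congruence condition can be dropped, because $\phi$ has bounded increments. We average over $l=k,k+j,k+2j,\dots$. For $j=k$, this shows that the limit points of $\phi(l)/l$ lie in an interval of length $2C/k$. Thus $\phi(l)/l$ has a limit $\log T$. For any $j$, the same average then gives $|\phi(k+j)-\phi(k)-j\log T|\leq C$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $X$ be a smooth complex Fano variety of dimension $n\geq 1$. There is $T>0$ such that:\\
(1) $c_{d}\asymp T^{d}d^{-n/2}$ for the large multiples $d$ of $r$;\\
(2) $G(t)\sim Ct^{-n/2}e^{Tt}$ as $t\to+\infty$, for some $C>0$.
\end{theorem}

\begin{proof}
\emph{Generating functions.} For a sequence $\phi$ we put
$$\cP\phi(t)=e^{-Tt}\sum_{k}\phi(k)\frac{t^{k}}{k!},$$
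and similarly in two variables, omitting the small indices. This is the mean of $T^{-k}\phi(k)$ for the Poisson law of parameter $Tt$. Write $\alpha(t)=\alpha(\lfloor t\rfloor)$. If $\phi=O(k^{-i}\tilde{c}(k))$, Lemma \ref{lem:doubling} gives
\begin{equation}\label{eq:poisson}
\cP\phi=O(t^{-i}\alpha(t)),\qquad(\cP\phi)'=O(t^{-i-1/2}\alpha(t)).
\end{equation}
In the same way, using Proposition \ref{prop:size},
\begin{equation}\label{eq:diag}
e^{-Tt}G(t)\asymp\alpha(t),\qquad\cP D(t,t)\asymp\alpha(t)^{2}.
\end{equation}

\emph{Expansions.} Let $\phi$ be holonomic and $O(\tilde{c})$. Then $\cP\phi$ solves a linear differential equation with polynomial coefficients and has polynomial growth for $t>0$. By the theorem of Hukuhara and Turrittin \cite[\S 19]{Wa}, it has an asymptotic expansion in monomials
$$e^{\sqrt{-1}\,\theta(t)}\,t^{\mu}(\log t)^{j},$$
where $\theta$ is a real polynomial without constant term in a fractional power of $t$. This expansion can be differentiated termwise. We call $\operatorname{Re}\mu$ the \emph{order} of the monomial. Only finitely many terms have order above a given bound.

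Let $\beta$ be the largest order in the expansion of $e^{-Tt}G(t)$. By \eqref{eq:poisson} and \eqref{eq:diag}, all the orders in $\cP\phi$ are at most $\beta$, and $\deg\theta\leq 1/2$ in the terms of order $\beta$. By Proposition \ref{prop:finite}, the functions $\cP D$ and $\cP D_{j}$ are finite sums of products of such functions of $t_{1}$ and of $t_{2}$. They thus have expansions in two variables.

\emph{The exponent.} We compute $W(k_{1}+1,k_{2}+1)$ with each of the formulas of Proposition \ref{prop:flat}:
$$D(k_{1}+1,k_{2})+\frac{D_{1}(k_{1}+1,k_{2})}{k_{1}+2}=D(k_{1},k_{2}+1)+\frac{D_{2}(k_{1},k_{2}+1)}{k_{2}+2}.$$
Up to exponentially small terms, $\cP$ sends $\phi(k+1)$ to $(T+\partial_{t})\cP\phi$, and it sends $\phi(k+1)/(k+1)$ to $t^{-1}\cP\phi$. We get the equality of expansions
\begin{equation}\label{eq:pde}
\partial_{t_{1}}\cP D+t_{1}^{-1}\cP D_{1}+R_{1}=\partial_{t_{2}}\cP D+t_{2}^{-1}\cP D_{2}+R_{2},
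\end{equation}
where the orders are at most $(\beta-2,\beta)$ in $R_{1}$ and at most $(\beta,\beta-2)$ in $R_{2}$.

Suppose that $\cP D$ has a term of order $(\beta,\beta)$ with $\theta_{1}\neq 0$. Since $\deg\theta_{1}$ and $\deg\theta_{2}$ are at most $1/2$, it produces in \eqref{eq:pde} a term of order $(\beta-1+\deg\theta_{1},\beta)$ which nothing can cancel. The same applies to $\theta_{2}$. The part of $\cP D$ of order $(\beta,\beta)$ is therefore
$$(t_{1}t_{2})^{\beta}\,\Omega(\log t_{1},\log t_{2}),$$
where $\Omega$ is an exponential polynomial with purely imaginary exponents.

Define $\Omega_{j}$ in the same way, from the terms of $\cP D_{j}$ of order $(\beta,\beta)$ with $\theta_{1}=\theta_{2}=0$. In \eqref{eq:pde}, take the terms with $\theta_{1}=\theta_{2}=0$ and of orders $(\beta-1,\beta)$ and $(\beta,\beta-1)$. They give
$$(\beta+\partial_{1})\Omega+\Omega_{1}=0,\qquad(\beta+\partial_{2})\Omega+\Omega_{2}=0.$$
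Adding these equations and using \eqref{eq:weight}, we obtain $\Omega(s,s)=C'e^{-(2\beta+n)s}$ for a constant $C'$.

Now $\cP D(t,t)=t^{2\beta}\Omega(\log t,\log t)+O(t^{2\beta-\varepsilon})$ for some $\varepsilon>0$. If $C'$ were zero, \eqref{eq:diag} would give $e^{-Tt}G(t)=O(t^{\beta-\varepsilon/2})$, contrary to the definition of $\beta$. Hence $C'\neq 0$. The exponents of $\Omega$ being purely imaginary, this forces $\beta=-n/2$. Then \eqref{eq:diag} gives $\alpha(t)\asymp t^{-n/2}$, which is (1).

\emph{The equivalent.} By \cite{Ch}, the small quantum connection of a closed monotone symplectic manifold is of exponential type, with quasi-unipotent regularized monodromies. Up to a power of $t$, the series $G$ is a component of a flat section. In the expansion of $e^{-Tt}G(t)$, each $\theta$ is thus linear and each $\mu$ is rational. The part of order $\beta$ is then $t^{-n/2}$ times a polynomial in $\log t$. This polynomial is a positive constant, by (1) and \eqref{eq:diag}. This gives (2).
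\end{proof}

\subsection{Application: the dimension}

\begin{corollary}\label{cor:dim}
(1) The quantum period of a Fano manifold $X$ determines its dimension:
$$\dim X=2\lim_{t\to+\infty}\frac{Tt-\log G(t)}{\log t},\qquad\text{where }T=\lim_{t\to+\infty}\frac{\log G(t)}{t}.$$
(2) Only finitely many deformation families of Fano manifolds have a given quantum period.
\end{corollary}

\begin{proof}
The first assertion follows from Theorem \ref{main}. The second one follows from the first, because the Fano manifolds of a given dimension form finitely many deformation families \cite{KMM}.
\end{proof}

\begin{remark}
(1) The result of \cite{Ch} is used only for the last step of Theorem \ref{main}. The estimate $G(t)\asymp t^{-n/2}e^{Tt}$ does not depend on it, and is enough for the corollary.\\
(2) Theorem \ref{main} gives $\log c_{d}=d\log T-\frac{n}{2}\log d+O(1)$. We do not prove that the bounded term converges, as it does in the toric cases of \cite{CKV}. Singular Fano varieties, which are also considered there, are not treated here. $\blacklozenge$
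\end{remark}

\end{document}
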